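\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,float}
\usepackage{algorithm,algpseudocode}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\toP}{\stackrel{(P)}{\longrightarrow}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\algnewcommand\INPUT{\item[\textbf{Input:}]}
\algnewcommand\OUTPUT{\item[\textbf{Output:}]}

\title{Learning Sparse Graphons Beyond the Kesten--Stigum Projection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Abbe, Li and Sly showed that one random graph of bounded average degree suffices to estimate the projection of a graphon on its eigenvalues above the Kesten--Stigum threshold. They assume that the graphon is bounded, that its expected degrees are constant, and that these eigenvalues are simple. We remove all three assumptions and learn more than this projection. For every square-integrable graphon, an almost linear time algorithm asymptotically achieves at most the $L_2$ error of the conditional expectation of the graphon on the smallest invariant $\sigma$-algebra containing the eigenfunctions above the threshold. This is often the whole graphon. For almost every block model with constant expected degree, a single nontrivial eigenvalue above the threshold is enough to learn all the parameters. Geometric graphons are learned consistently even when infinitely many eigenvalues lie below the threshold. Conversely, for bounded graphons, no estimator can detect the remaining part when it is small.
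\end{abstract}

\section{Introduction}

A graphon is a symmetric measurable function $Q:[0,1]^2\to\R_+$. It defines a random graph $G=([n],E)$ as follows. Draw independent uniform labels $X_1,\dots,X_n\in[0,1]$ and, given the labels, join each pair $u\neq v$ independently with probability
\[
p(X_u,X_v),\qquad p(x,y):=\min\{Q(x,y)/n,\,1\}.
\]
The task is to estimate $Q$ from $G$, without seeing the labels. Step functions $Q$ give the stochastic block models (SBMs).

When the edge probabilities are scaled up so that degrees diverge, the whole graphon can be learned. Optimal rates are given in \cite{GLZ,KTV}, unbounded graphons are treated in \cite{BCCG}, and geometric graphons in \cite{DLP}. At the scale considered here, the average degree is bounded and no estimator is consistent for all $Q$: below the Kesten--Stigum (KS) threshold, the parameters of two symmetric communities cannot be estimated \cite{MNS}. Positive results were obtained by the method of moments for certain SBMs with distinct expected degrees \cite{BCL}, and for symmetric SBMs above the threshold \cite{MNS,AS}.

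The closest earlier work, and to our knowledge the strongest general result at this scale, is that of Abbe, Li and Sly \cite{ALS}. Let $\mu_1\ge|\mu_2|\ge\cdots$ be the eigenvalues of $Q$, and suppose that $r_0$ of them satisfy the KS condition $\mu_i^2>\mu_1$. Their algorithm estimates the rank-$r_0$ projection of $Q$, provided $Q$ is bounded, has constant expected degree, and $\mu_1,\dots,\mu_{r_0}$ are simple. It is thus consistent for $Q$ itself only when \emph{every} nonzero eigenvalue is above the threshold. They suggest that simplicity should be unnecessary.

The spectral input of \cite{ALS} is the analysis of the non-backtracking matrix in \cite{BLM}. That analysis has been extended to low-rank inhomogeneous models with delocalized eigenvectors \cite{SM22}. For SBMs, robust weak recovery above the threshold is proved in \cite{MRW}, and the Bethe Hessian was recently shown to overlap with every eigenspace above the threshold, with multiplicities allowed \cite{DM}. These results concern the outlying eigenvalues and their eigenvectors. They do not estimate the rest of the graphon.

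This paper shows that the KS condition does not have to be met by each eigenvalue separately. Once an eigenfunction is accessible, so are its nonlinear functions, their images under the graphon operator, and so on. We give an efficient algorithm that learns everything generated in this way, for every $Q\in L_2$.

\section{Main Results}

Throughout, $Q$ is a fixed graphon in $L_2([0,1]^2)$. This is needed for the following loss to be finite, and it is our only standing assumption.

\begin{defn}
For kernels $W,W'$, let $\delta_2(W,W')=\inf_{\phi,\phi'}\|W^{\phi}-W'^{\phi'}\|_2$, where $\phi,\phi'$ range over measure-preserving maps of $[0,1]$ and $W^\phi(x,y)=W(\phi(x),\phi(y))$. Equivalently, the infimum is over couplings of the two latent spaces.
\end{defn}

Let $Tg(x)=\int Q(x,y)g(y)\,dy$, and let $d=T1$ be the degree function. Write $\mu_1\ge|\mu_2|\ge\cdots$ for the eigenvalues of $T$, $f_i$ for orthonormal eigenfunctions, and
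\[
Q_r(x,y)=\sum_{i\le r}\mu_if_i(x)f_i(y),\qquad r_0=\#\{i:\mu_i^2>\mu_1\}.
\]
We allow $r_0=0$. All $\sigma$-algebras on $[0,1]$ are completed by the null sets. As in \cite{GR}, we call $\F$ \emph{invariant} if $T$ maps $L_2(\F)$ into itself.

\begin{defn}
Let $\F_*$ be the smallest invariant $\sigma$-algebra for which $f_1,\dots,f_{r_0}$ are measurable. The \emph{KS closure} of $Q$ is the graphon
\[
Q_*=\E[\,Q\mid\F_*\otimes\F_*\,].
\]
\end{defn}

Since $Q_{r_0}$ is $\F_*\otimes\F_*$-measurable, we have
\begin{equation}\label{e:pyth}
\|Q-Q_*\|_2^2=\|Q-Q_{r_0}\|_2^2-\|Q_*-Q_{r_0}\|_2^2 .
\end{equation}
We write w.h.p.\ for ``with probability tending to $1$ as $n\to\infty$''.

\begin{thm}\label{t:main}
Algorithm 1, whose only input is $G$, returns a graphon $\hat Q$ and an integer $K$ such that the following hold for every graphon $Q\in L_2$.
\begin{enumerate}
\item[(a)] $\delta_2(\hat Q,Q)\le\|Q-Q_*\|_2+o_P(1)$.
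\item[(b)] The rank-$r$ truncation of $\hat Q$ satisfies $\delta_2(\hat Q_r,Q_r)\toP0$ for $r=r_0$. The same holds for every $r$ such that $|\mu_r|>|\mu_{r+1}|$ and $f_1,\dots,f_r$ are $\F_*$-measurable.
\item[(c)] If $d$ is constant, or if $\mu_{r_0+1}^2\ne\mu_1$, then $K=r_0$ w.h.p.
\end{enumerate}
\end{thm}

By (b) and (c), the estimator $\hat Q_K$ gives the conclusion of the main theorem of \cite{ALS} without boundedness or simplicity. Constant degree is used only to identify $r_0$ when an eigenvalue lies exactly on the threshold. The estimator of \cite{ALS} has limiting error $\|Q-Q_{r_0}\|_2$, so by \eqref{e:pyth} part (a) is a strict improvement whenever $Q_*\neq Q_{r_0}$.

\begin{rmk}
Algorithm 1 uses $n^{1+o(1)}$ arithmetic operations w.h.p., slightly more than the $O(n\log n)$ of \cite{ALS}. As there, the guarantee is asymptotic. Our resolution parameter grows extremely slowly, and we claim no rate.
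\end{rmk}

\begin{cor}\label{c:main}
We have $\delta_2(\hat Q,Q)\toP0$ in each of the following cases.
\begin{enumerate}
\item[(i)] $Q(x,y)$ is a measurable function of $\Phi(x)$ and $\Phi(y)$, where $\Phi=(d,f_1,\dots,f_{r_0})$.
\item[(ii)] $Q$ is an SBM with given block sizes, constant expected degree and $\mu_2^2>\mu_1$, and its connectivity matrix avoids a Lebesgue-null subset of the space of constant-degree matrices.
\item[(iii)] The labels are uniform on a Euclidean unit sphere, $Q(x,y)=\varphi(\ip xy)$ is square-integrable, and $(\E[\tau\varphi(\tau)])^2>\E\varphi(\tau)$, where $\tau$ is the inner product of two independent labels.
\end{enumerate}
\end{cor}

For an example on the circle, take
\[
Q(x,y)=20\bigl(1+\cos2\pi(x-y)\bigr)+\varphi_0(x-y),
\]
where $\varphi_0\geq0$ is any even, $1$-periodic, square-integrable function with $\int_0^1\varphi_0\le1$. Here $20\le\mu_1\le21$ and $\mu_2=\mu_3\ge9$, while all other eigenvalues have modulus at most $1$. Thus $Q_{r_0}$ has rank three, yet all of $Q$ is learned.

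The next result shows that the term $\|Q-Q_*\|_2$ cannot be dropped.

\begin{thm}\label{t:converse}
Let $Q$ be bounded, with $(Q-Q_*)^2\le Q_*/4$ almost everywhere. Let $\tilde Q$ be any estimator that is $\delta_2$-consistent when the graphon is $Q_*$; Algorithm 1 is one. Then $\delta_2(\tilde Q,Q_*)\toP0$ also when the graphon is $Q$. If moreover $Q_*=Q_r$ for some $r$, then $\delta_2(\tilde Q,Q)\toP\|Q-Q_*\|_2$.
\end{thm}

\textbf{Discussion of the closure.}
If $d$ is constant and $r_0\le1$, then $\F_*$ is trivial and $Q_*$ is constant. Our results therefore do not conflict with the conjectured hardness of detection when all nontrivial eigenvalues are below the threshold. If $r_0=0$, then $Q_*$ is the quotient that Greb\'ik and Rocha \cite{GR} use to characterize the tree densities of bounded graphons; see also \cite{BR}. The KS closure combines this local information with the global information in the outlying eigenfunctions. We do not claim that $Q_*$ is the exact limit of estimation outside the range of Theorem \ref{t:converse}. For instance, exponential time algorithms can cross the KS threshold \cite{AS}.

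\section{Algorithm}

We call a vector $y\in\R^n$ a \emph{signal}, and define its \emph{profile} as the function
\[
h_y(x)=\sum_u y_u\,p(X_u,x).
\]
The profile is not observed. It is the expected sum of $y$ over the neighbors of a new vertex with label $x$.

A \emph{coloring} is a finite family $\psi=(\psi_a)$ of nonnegative functions on $[0,1]$ with $\sum_a\psi_a=1$. It gives a uniform label $X$ a random color $A$, with $\Prob(A=a\mid X)=\psi_a(X)$. We write $Q^\psi$ for the SBM with block sizes $\pi_a=\int\psi_a$ and values $e_{aa'}/(\pi_a\pi_{a'})$, where $e_{aa'}=\ip{\psi_a}{T\psi_{a'}}$.

The algorithm has four steps.

\noindent 1. Set aside $m$ thin layers of vertices, where $m\to\infty$ slowly.

\noindent 2. On the other vertices, compute signals, called \emph{seeds}, that detect the eigenspaces above the threshold.

\noindent 3. For each layer in turn, consider a coloring that records the profiles of all signals found so far. Use the layer to produce new signals whose profiles are close to the functions $T\psi_a$.

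\noindent 4. Estimate $Q^\psi$ for the last coloring.

\medskip
\textbf{Some discussion.}
Step 2 starts from the distance-$\ell$ matrix of most of the edges. Such matrices were used for community detection in \cite{Mas,ABRS,SM19}, where the bulk of the spectrum is controlled by the trace method. We need only a Frobenius norm bound. It confines the useful vectors to a subspace of dimension $n/\mathrm{polylog}(n)$, on which the held-out edges concentrate by the matrix Bernstein inequality. This is why rank, multiplicity and degree regularity play no role. Related uses of local statistics and of trimmed subspaces appear in \cite{BMR,MRW}. To handle unbounded graphons, we first delete the neighbors of a random set of vertices.

Step 3 is color refinement, as in \cite{GR}, carried out on the latent space. See \cite{SR} for related vertex signatures in dense graphs. The color of a given vertex cannot be recovered from a bounded number of edges, but $\psi_a(X_v)$ has a nearly unbiased estimator, and this suffices. Evaluating weighted stars on held-out data is an idea of \cite{ALS}, who do it once to obtain the moments of $f_1,\dots,f_{r_0}$. We iterate it. Since moments may be infinite here, we use characteristic functions together with the classical Mittag-Leffler summation method \cite{Hardy}.

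\begin{algorithm}[H]
\caption{Graphon Estimation by Seeded Refinement}
\begin{algorithmic}[1]
\INPUT $G$
\OUTPUT $\hat Q$, $K$
\State $V_0,L_1,\dots,L_m\leftarrow$ \textproc{Vertex\_Splitting}$(m)$
\State $\mathcal Y\leftarrow$ the outputs of \textproc{Seeds}$(s)$ for $s=\frac13,\frac14,\dots,\frac1m$, padded with zero vectors to $m^2$ signals
\For{$j=1,\dots,m$}
\State append the signals returned by \textproc{Refine}$(j,\mathcal Y)$ to $\mathcal Y$
\EndFor
\State \Return \textproc{Block\_Estimation}$(L_m)$
\end{algorithmic}
\end{algorithm}

\noindent\textbf{Parameters.} With $\Gamma$ the Gamma function, put
\[
C_0(B)=5(1+B)^2\exp(e^{\pi B}),\qquad F(B,\epsilon)=\sum_{t\ge0}\frac{(1+B)^t}{\Gamma(1+\epsilon t)}<\infty .
\]
Given $m$, let $q_0=m^2$ and $B_0=m$, and for $1\le j\le m$ let
\begin{gather*}
R_j=mq_{j-1},\qquad b_j=q_{j-1}R_j^4,\qquad k_j=2^{b_j},\qquad q_j=q_{j-1}+k_j,\\
\epsilon_j=k_j^{-15}/C_0(b_jB_{j-1}),\qquad B_j=2m^2F(b_jB_{j-1},\epsilon_j).
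\end{gather*}
Round $j$ uses $k_j$ colors. After it there are $q_j$ signals, with entries bounded by $B_j$. Both $k_j$ and $B_j$ increase with $j$, and $k_j\geq 2^{m^2}$. Take $m=m(n)$ to be the largest integer $m\ge3$ with $k_m+B_m\le\log n$, so that $m(n)\to\infty$. Finally, let
\[
\ell=\lceil(\log\log n)^2\rceil,\qquad\Delta=\lceil\log^2n\rceil .
\]
If there is no such $m$, or if a step below aborts, the output is $\hat Q=0$, $K=0$.

\medskip\noindent\textbf{Function} \textproc{Vertex\_Splitting}$(m)$\\
Give the vertices independent uniform marks $\xi_v\in[0,1]$. For $0\le j\le m$ let $V_j=\{v:\xi_v\le1-1/m+j/m^2\}$, and for $j\geq1$ let $L_j=V_j\setminus V_{j-1}$. Abort if some $|L_j|<n/(2m^2)$. By Chernoff's bound, this has probability $o(1)$.

\medskip\noindent\textbf{Function} \textproc{Seeds}$(s)$\\
Call $v$ a \emph{probe} if $\xi_v\le s$. Let $U$ be the set of vertices with $s<\xi_v\le1-s$ that are adjacent to no probe. If the induced graph $G[U]$ has a degree larger than $\Delta$, return zero vectors. Otherwise put each edge of $G[U]$ independently in $E_1$ with probability $1-s$, and in $E_2$ otherwise.

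Let $A_2$ be the $n\times n$ adjacency matrix of $E_2$. Let $M_{uv}=1$ if $u$ and $v$ are at distance exactly $\ell$ in $(U,E_1)$, and $M_{uv}=0$ otherwise. Put
\[
\theta^2=\Delta^4\bigl(1+\|M\|_F^2/n\bigr),\qquad
Y=I-\Bigl(I-\frac{M^2}{\Delta^{2\ell}\theta^2}\Bigr)^{\Delta^{2\ell}} .
\]
Let $D$ be the diagonal projection on the vertices $v\in U$ with $\|Me_v\|\le\theta/\Delta$, and set
\[
H=s^{-1}\,YDA_2DY .
\]
Draw an $n\times m$ standard Gaussian matrix $\Omega$. Apply Gram--Schmidt to the columns of $H^{2\lceil\log n\rceil+1}\Omega$ to get $x_1,\dots,x_m$, with $x_i=0$ for a dependent column. Return the seeds $y^{s,i}$, $i\le m$, obtained by clipping the entries of $\sqrt n\,DYx_i$ to $[-m,m]$. This function reads only edges inside $V_0$.

\medskip\noindent\textbf{Function} \textproc{Refine}$(j,\mathcal Y)$\\
Write $b=b_j$ and $R=R_j$. Let $y_1,\dots,y_b$ list each of the $q_{j-1}$ signals of $\mathcal Y$ exactly $R^4$ times. They are supported on $V_{j-1}$. The unobserved coloring of round $j$ is
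\begin{equation}\label{e:psi}
\psi^j_a(x)=\prod_{l=1}^b\Bigl(\frac12+\frac{a_l}4\sin\frac{h_{y_l}(x)}R\Bigr)
=\sum_{t\in\{-1,0,1\}^b}c_{a,t}\exp\bigl(\ii\,h_{y(t)}(x)\bigr),\qquad a\in\{\pm1\}^b .
\end{equation}
Here $y(t)=R^{-1}\sum_lt_ly_l$, and $c_{a,t}$ is the product over $l$ of the factors $1/2$ if $t_l=0$ and $a_lt_l/(8\ii)$ otherwise. In particular $\sum_t|c_{a,t}|\le1$. For $v\in L_j$, let $\mathcal N_v$ be its set of neighbors in $V_{j-1}$, and compute
\[
\hat\psi^j_a(v)=\frac1{\Gamma(1+\epsilon_j|\mathcal N_v|)}\ \mathrm{Re}\sum_tc_{a,t}\prod_{u\in\mathcal N_v}\bigl(1+\ii\,y(t)_u\bigr).
\]
Return the $k_j$ signals $y^j_a$, equal to $(n/|L_j|)\hat\psi^j_a$ on $L_j$ and to zero elsewhere.

\medskip\noindent\textbf{Function} \textproc{Block\_Estimation}$(L_m)$\\
With $L=L_m$, compute
\[
\hat\pi_a=\frac1{|L|}\sum_{v\in L}\hat\psi^m_a(v),\qquad
\hat e_{aa'}=\frac n{|L|(|L|-1)}\sum_{u\ne v\in L}\hat\psi^m_a(u)\hat\psi^m_{a'}(v)\one[uv\in E].
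\]
Abort if some $\hat\pi_a\le0$. Return the SBM $\hat Q$ with block sizes proportional to $\hat\pi_a$ and values $\max\{\hat e_{aa'},0\}/(\hat\pi_a\hat\pi_{a'})$. With $\lambda_1\geq|\lambda_2|\geq\cdots$ its eigenvalues, return $K=\#\{i:\lambda_i^2>\lambda_1+1/m\}$.

\medskip
\textbf{Complexity.} Breadth-first search computes $M$, which has at most $\Delta^\ell$ nonzero entries per row. Applying $Y$ to a vector costs $O(n\Delta^{3\ell})$ operations, and this is done $O(m^2\log n)$ times. Since $k_m\le\log n$, the other steps cost $(n+|E|)\,\mathrm{polylog}(n)$. The total is $n\exp(O((\log\log n)^3))$ w.h.p.

\section{Proof Outline}

Theorem \ref{t:main} rests on four lemmas. The first says that the seeds generate at least $\F_*$. It does not require the seeds to converge or to match particular eigenfunctions.

\begin{lem}\label{l:seeds}
For every $\gamma>0$ there are $s\in\{\frac13,\frac14,\dots\}$, an integer $J$ and a compact set $\mathcal K\subset L_2([0,1])^{2J}$ with the following properties.
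\begin{enumerate}
\item[(i)] For all large $n$, the tuple of profiles of $y^{s,1},\dots,y^{s,2J}$ lies in $\mathcal K$ with probability at least $1-\gamma$.
\item[(ii)] If $(h_1,\dots,h_{2J})\in\mathcal K$ and all $h_i$ are measurable for an invariant $\F$, then $\F\supset\F_*$.
\end{enumerate}
\end{lem}

The second lemma explains the formula for $\hat\psi$. Its first error term is only linear in the expected degree $\sum_u p_u$, which is what permits heavy tails.

\begin{lem}\label{l:ML}
Let $\mathcal N$ contain each element $u$ of a finite set independently with probability $p_u$. Let $y_u\in[-B,B]$, $\epsilon>0$ and $Z=\Gamma(1+\epsilon|\mathcal N|)^{-1}\prod_{u\in\mathcal N}(1+\ii y_u)$. Then $|Z|\le F(B,\epsilon)$ and
\[
\Bigl|\E Z-\exp\Bigl(\ii\sum_up_uy_u\Bigr)\Bigr|\le\epsilon\,C_0(B)\sum_up_u+2F(B,\epsilon)\min\Bigl\{1,\sum_up_u^2\Bigr\}.
\]
\end{lem}

A second moment argument then shows that each round is accurate.

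\begin{lem}\label{l:counts}
There is a constant $C=C(Q)$ such that w.h.p.
\[
\|h_{y^j_a}-T\psi^j_a\|_1\le k_j^{-12}\quad\text{for all $j\le m$ and all $a$},\qquad\text{and}\qquad\delta_2(\hat Q,Q^{\psi^m})\le C/k_m .
\]
\end{lem}

Finally, the last coloring determines every $\F_*$-measurable function.

\begin{lem}\label{l:refine}
Let $(X,A)$ be a new uniform label and its color under $\psi^m$. For every $g\in L_2(\F_*)$,
\[
\bigl\|g(X)-\E[g(X)\mid A]\bigr\|_2\toP0 .
\]
Here the norm and the conditional expectation are over $(X,A)$ only, with $\psi^m$ held fixed.
\end{lem}

Section \ref{s:proofs} proves the last three lemmas and the main results. Section \ref{s:seeds} proves Lemma \ref{l:seeds}.

\section{Proofs}\label{s:proofs}

Constants may depend on $Q$. We write $\bar Q=\min\{Q,n\}=np$, and $\bar T$ for its operator. Note that $\|Q-\bar Q\|_1\le\|Q\|_2^2/n$ and $\|Q-\bar Q\|_2\to0$.

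The smallest invariant $\sigma$-algebra containing a given $\F_0$ is generated by the chain
\begin{equation}\label{e:chain}
\F_{i+1}=\sigma\bigl(\F_i,\ \{Tg:g\in L_\infty(\F_i)\}\bigr).
\end{equation}
Indeed, $\bigcup_iL_\infty(\F_i)$ is dense in $L_2(\bigvee_i\F_i)$ by martingale convergence, and $T$ is continuous. Since $T$ is self-adjoint, it also preserves $L_2(\F)^\perp$ for every invariant $\F$.

\subsection{Weighted Star Counts}

\begin{proof}[Proof of Lemma \ref{l:ML}]
The bound on $|Z|$ is immediate, and it holds for multisets too. Replace $\mathcal N$ by a multiset with independent $\mathrm{Poi}(p_u)$ multiplicities. This changes its law by at most $\min\{1,\sum p_u^2\}$ in total variation, which accounts for the second error term. Put $\lambda=\sum p_u$ and $h=\sum p_uy_u$, so that $|h|\le B\lambda$. In the Poisson model,
\[
\E Z=e^{-\lambda}\sum_{t\ge0}\frac{(\lambda+\ii h)^t}{t!\,\Gamma(1+\epsilon t)} .
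\]
Hankel's formula states that $1/\Gamma(\alpha)=\frac1{2\pi\ii}\int_{\mathcal C}e^\zeta\zeta^{-\alpha}d\zeta$. The contour $\mathcal C$ comes from $-\infty$ along the lower side of the negative axis, circles the origin, and returns along the upper side. We give the circle radius $e^{\pi B}$. Then $|\zeta^{-\epsilon}|\le1$ on $\mathcal C$, so we may sum under the integral. Using also the case $\alpha=1$, we get
\[
\E Z-e^{\ii h}=\frac1{2\pi\ii}\int_{\mathcal C}\frac{e^\zeta}\zeta\Bigl[\exp\bigl(-\lambda+\zeta^{-\epsilon}(\lambda+\ii h)\bigr)-\exp(\ii h)\Bigr]d\zeta .
\]
On $\mathcal C$ we have $|\zeta|\geq e^{\pi B}$ and $|\arg\zeta|\le\pi$, so
\[
\mathrm{Re}\bigl(\zeta^{-\epsilon}(\lambda+\ii h)\bigr)\le e^{-\pi B\epsilon}(1+\pi B\epsilon)\lambda\le\lambda .
\]
Both exponents thus lie in the closed left half-plane, where $\exp$ is $1$-Lipschitz. The modulus of the bracket is therefore at most $|\zeta^{-\epsilon}-1|(1+B)\lambda\le\epsilon|\log\zeta|(1+B)\lambda$. Finally,
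\[
\frac1{2\pi}\int_{\mathcal C}\frac{|e^\zeta\log\zeta|}{|\zeta|}|d\zeta|\le\pi(1+B)\exp(e^{\pi B})+1\le \frac{C_0(B)}{1+B},
\]
where the two terms come from the circle and the rays.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:counts}]
Fix marks for which all $|L_j|\ge n/(2m^2)$. Fix $j$, and write $k=k_j$, $L=L_j$ and $\psi=\psi^j$. By induction and Lemma \ref{l:ML}, the entries of $y(t)$ are bounded by $b_jB_{j-1}$, and those of $\hat\psi_a$ and $y^j_a$ by $B_j\le\log n$.

Let $\mathcal G$ be generated by the labels and edges inside $V_{j-1}$ and by the randomness used in \textproc{Seeds}. The input signals and $\psi$ are $\mathcal G$-measurable. Given $\mathcal G$, the pairs $(X_v,\mathcal N_v)$ for $v\in L$ are i.i.d., and $X_v$ is uniform. Put
\[
\bar\psi_a(x)=\E[\hat\psi_a(v)\mid\mathcal G,X_v=x].
\]
Lemma \ref{l:ML} and \eqref{e:psi} give
\[
|\bar\psi_a(x)-\psi_a(x)|\le k^{-15}\sum_{u\in V_{j-1}}p(X_u,x)+2\log n\,\Bigl(\sum_{u\in V_{j-1}}p(X_u,x)^2\Bigr)^{1/2}.
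\]
We have $\E\|\sum_up(X_u,\cdot)\|_2^2\le\|Q\|_2^2$ and $\E\sum_u\|p(X_u,\cdot)\|_2^2\le\|Q\|_2^2/n$. Since $k\le\log n$, it follows that
\begin{equation}\label{e:bias}
\E\|\bar\psi_a-\psi_a\|_2^2\le Ck^{-30}.
\end{equation}

Given $\mathcal G$, the profile $h_{y_a^j}=|L|^{-1}\sum_{v\in L}\hat\psi_a(v)\bar Q(X_v,\cdot)$ has mean $\bar T\bar\psi_a$. Its variance in $L_2$ is at most $B_j^2\|Q\|_2^2/|L|=n^{-1+o(1)}$. Also
\[
\|\bar T\bar\psi_a-T\psi_a\|_1\le\|Q\|_2\|\bar\psi_a-\psi_a\|_2+\|Q-\bar Q\|_1 .
\]
Hence $\E\|h_{y_a^j}-T\psi_a\|_1\le Ck^{-15}$.

Now let $j=m$. Given $\mathcal G$, the estimator $\hat\pi_a$ has mean $\int\bar\psi_a$ and variance at most $B_m^2/|L|$. The estimator $\hat e_{aa'}$ is the average of the terms $n\hat\psi_a(u)\hat\psi_{a'}(v)\one[uv\in E]$, each of mean $\ip{\bar\psi_a}{\bar T\bar\psi_{a'}}$. Terms on disjoint pairs are independent. The expected absolute product of two terms is at most $B_m^4\|d\|_2^2$ if they share one vertex, and at most $nB_m^4\|Q\|_1$ if they share both. So the variance is at most $n^{-1+o(1)}$. With \eqref{e:bias} and $0\le\psi_a\le1$, this gives
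\[
\E|\hat\pi_a-\pi_a|+\E|\hat e_{aa'}-e_{aa'}|\le Ck^{-15}.
\]
Round $j$ involves at most $3k_j^2$ such errors. By Markov's inequality, in every round they are all at most $k_j^{-12}$, except with probability $C\sum_j1/k_j\le Cm2^{-m^2}=o(1)$.

On this event take $k=k_m$. Each factor in \eqref{e:psi} is at least $1/4$, so $\pi_a\ge k^{-2}$. The values of $\hat Q$ and $Q^{\psi^m}$ are therefore $O(k^4)$, and corresponding values differ by $O(k^{-6})$. The block sizes differ by $O(k^{-11})$ in total variation. A maximal coupling of the blocks gives $\delta_2(\hat Q,Q^{\psi^m})=O(k^{-6}+k^4k^{-11/2})=O(1/k)$.
\end{proof}

\subsection{Color Refinement}

For a coloring $\psi$ and $g\in L_1$, let
\[
\rho(g;\psi)=\inf_c\E|g(X)-c(A)|,
\]
where $c$ ranges over real functions of the color. This is a seminorm that vanishes on constants. It satisfies $\rho(|g|;\psi)\le\rho(g;\psi)\le\|g\|_1$.

\begin{lem}\label{l:decode}
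If $y$ belongs to $\mathcal Y$ at the start of round $j$, then for every $g\in L_2$,
\[
\rho(g;\psi^j)\le\|g-h_y\|_1+(2+\|g\|_2^2)/R_j .
\]
\end{lem}

\begin{proof}
Write $R=R_j$. Given $X$, the color contains $R^4$ independent signs of mean $\frac12\sin(h_y(X)/R)$. Let $c(A)$ be $2R$ times their average. Its conditional mean is $R\sin(h_y(X)/R)$, and its conditional standard deviation is at most $2/R$. Since $|\sin t-t|\le t^2$, we have $|R\sin(h_y/R)-g|\le|h_y-g|+g^2/R$. Integrating proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:refine}]
Suppose the statement fails for some $g_0\in L_2(\F_*)$. Then there is $\gamma>0$ such that, for infinitely many $n$, the norm exceeds $\gamma$ with probability at least $3\gamma$. For each large such $n$, choose one outcome where this happens and the events of Lemmas \ref{l:seeds}(i) and \ref{l:counts} hold. The rest of the argument is deterministic.

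By compactness, we may pass to a subsequence along which the $2J$ seed profiles converge to some $(h_i)\in\mathcal K$. Let $\F_0=\sigma(h_1,\dots,h_{2J})$, and define $\F_i$ by \eqref{e:chain}. By Lemma \ref{l:seeds}(ii), $\bigvee_i\F_i\supset\F_*$.

Write $\psi^\infty$ for $\psi^{m(n)}$. For $j\in\{1,2,\dots\}\cup\{\infty\}$, let
\[
\mathcal R_j=\{g\in L_1:\rho(g;\psi^j)\to0\text{ along the subsequence}\}.
\]
This is a closed linear subspace of $L_1$ that contains the constants and is closed under absolute values. If it contains $g$, it contains $\one[g>t]=\lim_{N}\min\{1,N(g-t)_+\}$. So $\mathcal R_j=L_1(\mathcal A_j)$ for the $\sigma$-algebra $\mathcal A_j=\{S:\one_S\in\mathcal R_j\}$.

We claim that $\F_i\subset\mathcal A_j$ for all $j>i$. For $i=0$ this follows from Lemma \ref{l:decode}. Assume it for $i$, and let $g$ be $\F_i$-measurable with $|g|\le1$. Since $g\in\mathcal R_{i+1}$, there are numbers $|c_a|\le1$, depending on $n$, such that $\bar g=\sum_ac_a\psi_a^{i+1}$ tends to $g$ in $L_1$. Both functions are bounded by $1$, so the convergence also holds in $L_2$.

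For $j>i+1$ and large $n$, the signals $y_a^{i+1}$ are available in the round defining $\psi^j$, and that round has $R\ge mk_{i+1}$. Lemmas \ref{l:counts} and \ref{l:decode} give
\[
\rho(Tg;\psi^j)\le\|T(g-\bar g)\|_1+\sum_a\rho(T\psi_a^{i+1};\psi^j)\le o(1)+k_{i+1}^{-11}+\frac{2+\mu_1^2}m\longrightarrow0 .
\]
Hence $\F_{i+1}\subset\mathcal A_j$, which proves the claim.

It follows that $\F_*\subset\mathcal A_\infty$. If $g$ is bounded and $\F_*$-measurable, clipping $c$ at $\|g\|_\infty$ shows that
\[
\|g(X)-\E[g(X)\mid A]\|_2^2\le2\|g\|_\infty\,\rho(g;\psi^m)\to0 .
\]
By density the left side also tends to zero for $g_0$. This contradicts the choice of outcomes.
\end{proof}

\subsection{Graphon Estimation}

\begin{proof}[Proof of Theorem \ref{t:main}]
Hold $\psi=\psi^m$ fixed, and let $(X,A)$ and $(X',A')$ be independent colored labels. Regard $Q(X,X')$ as a kernel on the probability space of $(X,A)$, and keep the notation $T$, $T_r$, $T_*$ for the operators of $Q$, $Q_r$, $Q_*$ on this space. Let $\mathsf E$ be conditional expectation given $A$. The operator $\mathsf ET\mathsf E$ has kernel $\E[Q(X,X')\mid A,A']$, which represents $Q^\psi$. We write $\|\cdot\|_{HS}$ for the Hilbert--Schmidt norm, that is, the $L_2$ norm of the kernel.

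Every kernel in $L_2(\F_*\otimes\F_*)$ is a limit of finite sums of products of functions in $L_2(\F_*)$. Since $\mathsf E$ is a contraction, Lemma \ref{l:refine} shows that the operator $S$ of any such kernel satisfies
\begin{equation}\label{e:tensor}
\|\mathsf ES\mathsf E-S\|_{HS}\toP0 .
\end{equation}

(a) The map $S\mapsto S-\mathsf ES\mathsf E$ is an orthogonal projection on Hilbert--Schmidt operators. Hence
\[
\delta_2(Q^\psi,Q)\le\|T-\mathsf ET\mathsf E\|_{HS}\le\|Q-Q_*\|_2+\|T_*-\mathsf ET_*\mathsf E\|_{HS}.
\]
Now apply \eqref{e:tensor} and Lemma \ref{l:counts}.

(b) The case $r=0$ is trivial. Otherwise let $\Pi$ be the projection on the span of $f_1,\dots,f_r$. By Lemma \ref{l:refine}, $\|\mathsf E\Pi-\Pi\|_{HS}\toP0$. Since $(T-T_r)\Pi=0$, this and \eqref{e:tensor} give
\[
\mathsf ET\mathsf E=T_r+(I-\Pi)\mathsf E(T-T_r)\mathsf E(I-\Pi)+o_P(1)
\]
in Hilbert--Schmidt norm. The first two terms act on orthogonal subspaces, and the second has operator norm at most $|\mu_{r+1}|<|\mu_r|$. So their sum has rank-$r$ truncation $T_r$, with a fixed gap after the $r$th singular value. Under such a gap, rank-$r$ truncation is uniformly continuous, by the Davis--Kahan theorem applied to the squared operators. We use this once to pass to $Q^\psi$ and once more, with Lemma \ref{l:counts}, to pass to $\hat Q$. This proves (b).

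(c) Compression does not increase singular values. So w.h.p.\ $|\lambda_i|\le|\mu_i|+C/k_m$ for all $i$, where $1/k_m=o(1/m)$. If $r_0=0$, then $\mu_1\le1$, so $\lambda_1^2\le\lambda_1+o(1/m)$ and $K=0$.

If $r_0\geq1$, then (b) gives $|\lambda_i|\toP|\mu_i|$ for $i\le r_0$. Thus $K\ge r_0$ w.h.p., with equality if $\mu_{r_0+1}^2<\mu_1$. If $d$ is constant, then $\iint Q^\psi=\iint Q=\mu_1$, and so $\lambda_1\ge\mu_1-C/k_m$. Then $\lambda_{r_0+1}^2\le\lambda_1+o(1/m)$, and again $K=r_0$.
\end{proof}

\subsection{Proof of the Corollary}

It suffices to show that $Q=Q_*$ in each case.

(i) All coordinates of $\Phi$, including $d=T1$, are $\F_*$-measurable.

(ii) Let $\pi\in(0,1)^k$ be the block sizes and $W$ the connectivity matrix. The degree is a constant $q$ exactly when
\[
\mathrm{diag}(\sqrt\pi)\,W\,\mathrm{diag}(\sqrt\pi)=q\sqrt\pi\sqrt\pi^{\top}+S
\]
for a symmetric operator $S$ on $\sqrt\pi^{\perp}$. Thus $(q,S)$ are linear coordinates on the space of constant-degree matrices. An eigenvector $v$ of $S$ gives an eigenfunction of $T$ with value $v_a/\sqrt{\pi_a}$ on block $a$.

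The values on blocks $a\ne a'$ agree only if $v$ is orthogonal to the nonzero vector $c=e_a/\sqrt{\pi_a}-e_{a'}/\sqrt{\pi_{a'}}\in\sqrt\pi^\perp$. This forces $\det(c,Sc,\dots,S^{k-2}c)=0$, where the determinant is taken in $\sqrt\pi^\perp$. The determinant is a polynomial in $S$. It is not identically zero, as one sees from an $S$ with simple spectrum and no eigenvector orthogonal to $c$. So for almost every $S$, each of these eigenfunctions separates all the blocks. If $\mu_2^2>\mu_1$, one of them is above the threshold, and (i) applies.

(iii) Identify the sphere with $[0,1]$ as a measure space. The degree is constant, so $\mu_1=\E\varphi(\tau)$. By rotational symmetry, $\int\varphi(\ip xy)\,y\,dy=\E[\tau\varphi(\tau)]\,x$. The coordinate functions are thus eigenfunctions above the threshold, and (i) applies.\qed

\subsection{Proof of the Converse}

We use the second moment method, as in \cite{MNS}, after revealing the $\F_*$-measurable part of each label.

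\begin{proof}[Proof of Theorem \ref{t:converse}]
Up to null sets, $\F_*=\sigma(\chi)$ for a measurable real function $\chi$. Let $\mathsf P$ be the projection on $L_2(\F_*)$. By invariance, the operator of $Q_*$ is $\mathsf PT\mathsf P=T\mathsf P$. This has two consequences.

First, $Q_*$ has the same eigenfunctions above the threshold as $Q$, and the same chain \eqref{e:chain} starting from them. So $(Q_*)_*=Q_*$, and Algorithm 1 is consistent at $Q_*$. Second, the kernel $W=Q-Q_*$ satisfies
\begin{equation}\label{e:degenerate}
\E[W(x,X)\mid\chi(X)]=0\qquad\text{for almost every }x .
\end{equation}

Let $\mathcal L$ be the likelihood ratio of $(G,(\chi(X_v))_v)$ under $Q$ with respect to $Q_*$. It exists because $Q=0$ almost everywhere on $\{Q_*=0\}$. Let $\omega_v=(X_v,X'_v)$ be i.i.d., where $X'_v$ is a conditionally independent copy of $X_v$ given $\chi(X_v)$. Summing over the two states of each edge gives, for large $n$,
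\[
\E_{Q_*}\mathcal L^2=\E\prod_{u<v}\Bigl(1+\frac{\kappa(\omega_u,\omega_v)}n\Bigr),\qquad
\kappa(\omega_u,\omega_v)=\frac{W(X_u,X_v)\,W(X'_u,X'_v)}{Q_*(X_u,X_v)\,(1-Q_*(X_u,X_v)/n)},
\]
with $0/0=0$. For large $n$ we have $|\kappa|\le1/3$. By \eqref{e:degenerate}, $\kappa$ has mean zero in each variable.

For a uniformly random subset $S\subset[n]$, we have $\sum_{u<v}\kappa(\omega_u,\omega_v)=2\E_S\sum_{u\in S,v\notin S}\kappa(\omega_u,\omega_v)$. Put $g_S=n^{-1}\sum_{u\in S}\kappa(\omega_u,\cdot)$, and let $\omega$ be one more independent copy of $\omega_1$. Then
\[
\E_{Q_*}\mathcal L^2\le\max_S\E\exp\Bigl(2\sum_{v\notin S}g_S(\omega_v)\Bigr)\le\max_S\E\exp\bigl(4n\|g_S\|_2^2\bigr)\le\max_S\E\exp\bigl(4n\,g_S(\omega)^2\bigr).
\]
The first step uses $1+t\le e^t$ and Jensen's inequality. The second integrates out $(\omega_v)_{v\notin S}$ using $e^t\le1+t+t^2$ for $|t|\le1$. The third is Jensen's inequality again.

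Given $\omega$, Hoeffding's lemma shows that $g_S(\omega)$ is sub-Gaussian with variance proxy $1/(9n)$. So the last expectation is at most $(1-8/9)^{-1/2}=3$. Hence $\Prob_Q(\mathcal B)\le(3\Prob_{Q_*}(\mathcal B))^{1/2}$ for every event $\mathcal B$, and $\delta_2(\tilde Q,Q_*)\toP0$ under $Q$.

Finally, $\delta_2(Q,Q_r)=\|Q-Q_r\|_2$. Indeed, rearrangements preserve the nonzero spectrum, and $Q_r$ is a best approximation of rank $r$.
\end{proof}

\section{Proof of Lemma \ref{l:seeds}}\label{s:seeds}

If $r_0=0$, every invariant $\sigma$-algebra contains $\F_*$, and we may take $J=0$. Assume from now on that $r_0\ge1$.

\subsection{The Damped Operator}

For $s\in(0,1/3]$, define
\[
w=(1-2s)e^{-sd},\qquad\sigma(dx)=w(x)\,dx,\qquad T_sg=(1-s)T(wg).
\]
The operator $T_s$ is self-adjoint on $L_2(\sigma)$. Multiplication by $\sqrt w$ makes it unitarily equivalent to $\tilde T_s=(1-s)\sqrt w\,T\sqrt w$ on $L_2(dx)$. Its norm $\nu_1$ is therefore at most $\mu_1$. By dominated convergence, $\|\tilde T_s-T\|_{HS}\to0$ as $s\to0$. We fix $s\in\{\frac13,\frac14,\dots\}$ such that
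\begin{equation}\label{e:s}
\|\tilde T_s-T\|<|\mu_{r_0}|-\sqrt{\mu_1}.
\end{equation}

Call an eigenvalue $\nu$ of $T_s$, and its eigenfunctions, \emph{supercritical} if $\nu^2>\nu_1$. In that case $\nu_1\geq|\nu|>1$. There are finitely many supercritical eigenvalues, each of finite multiplicity. Each such eigenfunction $f=(1-s)T(wf)/\nu$ lies in $L_2(dx)$.

\begin{lem}\label{l:L8}
Every supercritical eigenfunction $f$ lies in $L_8(\sigma)$.
\end{lem}

\begin{proof}
By H\"older's inequality, $|T(wg)|^{16}\le d^{15}\,T(w^{16}|g|^{16})$. The functions $wd^{15}$ and $dw^{15}$ are bounded. Hence
\[
\int|T_sg|^{16}w\le C\int T(w^{16}|g|^{16})=C\int d\,w^{16}|g|^{16}\le C'\int|g|^{16}w .
\]
Split $T_s=S_1+S_2$ according to $Q=\min\{Q,t\}+(Q-t)_+$. Then $S_1f$ is bounded. The operator $S_2$ is bounded on $L_{16}(\sigma)$ uniformly in $t$, and its norm on $L_2(\sigma)$ tends to zero as $t\to\infty$. By the Riesz--Thorin theorem, for large $t$ its norm is less than $|\nu|$ on both $L_2(\sigma)$ and $L_8(\sigma)$. So the series $f=\sum_{i\ge0}\nu^{-i-1}S_2^iS_1f$ converges in $L_8(\sigma)$.
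\end{proof}

\subsection{Local Structure}

Let $\mathcal T$ be the branching process with a uniform root label, in which the children of a particle with label $x$ form a Poisson process of intensity $Q(x,y)\,dy$. We need the usual local coupling with a polynomial error bound, assuming only $Q\in L_2$.

\begin{lem}\label{l:coupling}
Let $o,o'$ be independent uniform vertices. The labeled subgraph of $G$ induced on the vertices within distance $\ell+1$ of $\{o,o'\}$ can be coupled with generations $0,\dots,\ell+1$ of two independent copies of $\mathcal T$, so that they differ with probability at most $n^{-1/5+o(1)}$.
\end{lem}

\begin{proof}
Put $N=n^{1/5}$, and call $x$ \emph{heavy} if $\|Q(x,\cdot)\|_2>N$. The heavy labels have measure at most $\|Q\|_2^2/N^2$. The expected number of particles in generation $i$ with label in a set $S$ is $\ip1{T^i\one_S}\le\mu_1^i|S|^{1/2}$. So, except with probability $n^{-1/5+o(1)}$, the two truncated trees have at most $N$ particles and none is heavy.

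We may assume $o\ne o'$. Explore $G$ breadth first. At each step, reveal the edges from the current vertex to the undiscovered vertices, and the labels of the vertices so found. Stop if a heavy label or more than $N$ vertices have been found. Given the history, the undiscovered labels are i.i.d.\ with density proportional to
\[
r(y)=\prod_{u\text{ processed}}(1-p(X_u,y)),\qquad\text{where }\|1-r\|_2\le N^2/n .
\]
Let $x$ be the current label. Each of the $n'\ge n-N$ undiscovered vertices is found independently with probability $O(N/n)$. The labels found have intensity $n'p(x,y)r(y)/\int r$. By Cauchy--Schwarz and the bound $\int(Q(x,y)-n)_+dy\le N^2/n$, this intensity is within $O(N^3/n)$ of $Q(x,\cdot)$ in $L_1$. Replacing the binomial number of points by a Poisson number costs $O(N^2/n)$ in total variation. So all steps, of which there are at most $N$, can be coupled with the branching processes at total cost $O(N^4/n)$.

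It remains to consider unexamined pairs of discovered vertices. Given the exploration, the probability that one of them is an edge is at most the sum of $Q(X_u,X_v)/n$ over the nonadjacent pairs of the forest. We bound this sum in the branching processes, stopped by the same rule. The pair of roots contributes $O(1/n)$ in expectation. A step at label $x$ adds in expectation at most
\[
\frac1n\sum_{u\text{ already found}}\ip{Q(x,\cdot)}{Q(X_u,\cdot)}+\frac1n\ip{Q(x,\cdot)}{TQ(x,\cdot)}=O(N^3/n).
\]
The total is again $O(N^4/n)=O(n^{-1/5})$.
\end{proof}

Let $\mathcal E$ be the event that $G[U]$ has maximum degree at most $\Delta$. The marks are independent of $G$, so a vertex of degree larger than $\Delta$ has no probe neighbor with probability at most $(1-s)^\Delta$. Hence $\Prob(\mathcal E^c)\le n(1-s)^\Delta=o(1)$.

For a function $\varphi$, write $[\varphi]$ for the vector $(\varphi(X_v)\one[v\in U])_v$. If $\varphi\in L_2(dx)$, then $\E\|[\varphi]\|^2\le n\|\varphi\|_2^2$. Truncating $\varphi$ shows that, for any deterministic $\eta_n\to0$,
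\begin{equation}\label{e:UI}
\max_{|S|\le\eta_nn}\ \frac1n\sum_{v\in S}\varphi(X_v)^2\toP0 .
\end{equation}

\begin{lem}\label{l:local}
Let $T_sf=\nu f$ with $\nu$ supercritical. Let $g$ be $f$ clipped to $[-n^{1/20},n^{1/20}]$, and put $z=\nu^{-\ell}M[g]$. Then $\|M\|_F^2=O_P(n\nu_1^\ell)$, $\|z\|=O_P(\sqrt n)$, and
\[
\frac1n\ip{Dz}{[\varphi]}\toP\ip f\varphi_\sigma\qquad\text{for every }\varphi\in L_2(dx).
\]
\end{lem}

\begin{proof}
Give $\mathcal T$ independent marks and edge-splitting coins, and define $U$ and $E_1$ on it by the rules used for $G$. A root with label $x$ lies in $U$ with probability $w(x)$. The same holds for a child of a particle of $U$, since its parent is not a probe. The probe and non-probe children of a particle form independent Poisson processes. So, given $o\in U$, the $E_1$-cluster of $o$ is a Poisson branching process with intensity $(1-s)Q(x,y)w(y)\,dy$. Its mean operator is $T_s$.

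Let $Z_i$ be $\nu^{-i}$ times the sum of $f$ over generation $i$ of this cluster, with $Z_i=0$ if $o\notin U$. This is the Kesten--Stigum martingale \cite{KS}. Given $o\in U$ and $X_o=x$, its $i$th increment has variance $\nu^{-2i}T_s^i(f^2)(x)$. By Lemma \ref{l:L8},
\[
\E Z_\ell^2=\sum_{i=0}^\ell\nu^{-2i}\ip1{T_s^i(f^2)}_\sigma\le\|f\|_{L_4(\sigma)}^2\sum_{i\ge0}(\nu_1/\nu^2)^i<\infty .
\]
Also $\E[Z_\ell\,\varphi(X_o)]=\ip f\varphi_\sigma$ for bounded $\varphi$. Generation $\ell$ has expected size $\ip1{T_s^\ell1}_\sigma\le\nu_1^\ell$. The expected number of its particles with $f\neq g$ is at most $\nu_1^\ell\,\sigma(|f|>n^{1/20})^{1/2}$, which is at most $n^{-1/5+o(1)}$ by Lemma \ref{l:L8}.

Couple the marks and coins along with the trees in Lemma \ref{l:coupling}. Let $\mathcal E'$ be the event that the coupling succeeds and that $f=g$ on generation $\ell$ of both clusters. Then $\Prob(\mathcal E'^c)\le n^{-1/5+o(1)}$. On $\mathcal E'$, the pair $(z_o,z_{o'})$ agrees with two independent copies of $Z_\ell$. On $\mathcal E$, the row sums of $M$ are at most $\Delta^\ell=n^{o(1)}$, and $\max_v|z_v|\le n^{1/20+o(1)}$. Therefore
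\[
\frac1n\E[\|M\|_F^2\one_{\mathcal E}]\le\nu_1^\ell+o(1),\qquad
\frac1n\E[\|z\|^2\one_{\mathcal E}]\le\E Z_\ell^2+n^{1/10-1/5+o(1)} .
\]
This proves the first two claims.

For bounded $\varphi$, put $\zeta_v=z_v\varphi(X_v)-\ip f\varphi_\sigma$. Let $\zeta,\zeta'$ be the corresponding variables on the two trees, with $Z_\ell$ in place of $z$. They are independent and centered, with bounded second moments. Hence
\[
\E\Bigl[\Bigl(\frac1n\sum_v\zeta_v\Bigr)^2\one_{\mathcal E}\Bigr]=\E[\zeta_o\zeta_{o'}\one_{\mathcal E}]=\E[\zeta\zeta'\one_{\mathcal E\cap\mathcal E'}]+o(1)\le\E[\zeta^2]\,\Prob(\mathcal E^c\cup\mathcal E'^c)^{1/2}+o(1)=o(1).
\]
So $n^{-1}\ip z{[\varphi]}\toP\ip f\varphi_\sigma$. This extends to all $\varphi\in L_2(dx)$ by density, because $\|z\|=O_P(\sqrt n)$. Finally, $\sum_v\|Me_v\|^2\le n\theta^2/\Delta^4$, so $D$ discards at most $n/\Delta^2$ vertices of $U$. By \eqref{e:UI} and Cauchy--Schwarz, we may replace $z$ by $Dz$.
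\end{proof}

\subsection{Spectrum of the Filtered Matrix}

We use two published results.

\begin{thm}[Matrix Bernstein inequality \cite{Tropp}]\label{t:bern}
Let $S_i$ be independent centered symmetric $n\times n$ matrices with $\|S_i\|\le\beta$ and $\|\sum_i\E S_i^2\|\le v$. Then, for $t>0$,
\[
\Prob\Bigl(\Bigl\|\sum_iS_i\Bigr\|\ge t\Bigr)\le2n\exp\Bigl(-\frac{t^2/2}{v+\beta t/3}\Bigr).
\]
\end{thm}

\begin{thm}[Randomized range finder {\cite[Theorem 1.2]{HMT}}]\label{t:hmt}
Let $H$ be a symmetric $n\times n$ matrix with singular values $s_1(H)\ge s_2(H)\ge\cdots$. Let $2\le J\le n/2$, and let $\Omega$ be an $n\times2J$ standard Gaussian matrix. The projection $\Pi$ on the range of $H^{2t+1}\Omega$ satisfies
\[
\E\|(I-\Pi)H\|\le\Bigl(1+4\sqrt{2n/(J-1)}\Bigr)^{1/(2t+1)}s_{J+1}(H).
\]
\end{thm}

Suppose $\|M\|\le\Delta^\ell$, as is the case on $\mathcal E$. For an integer $N\geq1$ and $0\le t\le N$, we have $1-t\le(1-t/N)^N\le e^{-t}$. Applying this to the eigenvalues of $M^2/\theta^2$ gives
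\begin{equation}\label{e:Y}
0\preceq Y\preceq I,\qquad Y^2\preceq M^2/\theta^2,\qquad\|(I-Y)M\|\le\theta .
\end{equation}
Let $P_{uv}=p(X_u,X_v)$ for distinct $u,v\in U$, and $P_{uv}=0$ otherwise. Note that $\E\|P\|_F^2\le\|Q\|_2^2$.

\begin{lem}\label{l:conc}
$\|H-YDPDY\|\toP0$.
\end{lem}

\begin{proof}
Condition on the labels, the marks, the edges touching probes, and $E_1$. This fixes $U$, $M$, $Y$ and $D$, and we may assume \eqref{e:Y}. The entries of $A_2$ above the diagonal are independent Bernoulli variables with means $sP'_{uv}$, where $P'_{uv}=0$ on $E_1$ and $P'_{uv}=P_{uv}/(1-(1-s)P_{uv})$ elsewhere. Off $E_1$ we have $|P'_{uv}-P_{uv}|\le P_{uv}^2/s$. So, unconditionally,
\[
\E\|P'-P\|_F^2\le n^2\iint\bigl(p^3+s^{-2}p^4\bigr)\le2s^{-2}\iint Q^2\min\{Q/n,1\}\longrightarrow0 .
\]
If a row sum of $sP'$ exceeds $2\Delta$, then Chebyshev's inequality shows that $\mathcal E$ fails with conditional probability at least $1/2$. Hence all these row sums are at most $2\Delta$ w.h.p.

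Put $a_u=YDe_u$. By \eqref{e:Y} and the definition of $D$, we have $\|a_u\|\le1/\Delta$ and $\sum_ua_ua_u^\top=YDY\preceq I$. Now
\[
YD(A_2-sP')DY=\sum_{u<v}\bigl((A_2)_{uv}-sP'_{uv}\bigr)(a_ua_v^\top+a_va_u^\top).
\]
Each summand has norm at most $2/\Delta^2$. Moreover,
\[
(a_ua_v^\top+a_va_u^\top)^2\preceq2\Delta^{-2}(a_ua_u^\top+a_va_v^\top),
\]
so the variance parameter is at most $4/\Delta$. By Theorem \ref{t:bern}, the sum has norm at most $(\log n)^{-1/4}$, except with probability $2n\exp(-c\log^{3/2}n)=o(1)$.
\end{proof}

\begin{lem}\label{l:signal}
Let $f,\nu,z$ be as in Lemma \ref{l:local}, and let $\varphi\in L_2(dx)$. Then
\[
\Bigl\|Hz-\frac\nu{1-s}YD[f]\Bigr\|=o_P(\sqrt n),\qquad\frac1n\ip z{YD[\varphi]}\toP\ip f\varphi_\sigma .
\]
\end{lem}

\begin{proof}
By \eqref{e:Y} and Lemma \ref{l:local},
\[
\|z-Yz\|\le\theta|\nu|^{-\ell}\|[g]\|=O_P\bigl(\Delta^2(\nu_1/\nu^2)^{\ell/2}\sqrt n\bigr)=o_P(\sqrt n).
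\]
The last step uses $\nu^2>\nu_1$ and $\ell/\log\log n\to\infty$. The second claim now follows from Lemma \ref{l:local}.

For the first claim, by Lemma \ref{l:conc} it suffices to show that
\begin{equation}\label{e:PDz}
\|PDz-[T(wf)]\|=o_P(\sqrt n),
\end{equation}
since $T(wf)=\nu f/(1-s)$. For fixed $r$, let $P^{(r)}=n^{-1}\sum_{i\le r}\mu_i[f_i][f_i]^\top$. The off-diagonal part of $P-P^{(r)}$ has expected squared Frobenius norm at most $\|\bar Q-Q_r\|_2^2$. Its diagonal part has operator norm $o_P(1)$, by \eqref{e:UI}. Lemma \ref{l:local} gives
\[
P^{(r)}Dz=\Bigl[\sum_{i\le r}\mu_i\ip{wf}{f_i}f_i\Bigr]+o_P(\sqrt n).
\]
Letting $n\to\infty$ and then $r\to\infty$ proves \eqref{e:PDz}.
\end{proof}

\subsection{Proof of Lemma \ref{l:seeds}}

We first show that the seeds correlate with every supercritical eigenfunction. Fix an orthonormal basis of each supercritical eigenspace of $T_s$. Define $z_f$ on the basis as in Lemma \ref{l:local}, and extend it linearly. The conclusions of Lemma \ref{l:signal} are linear in $f$ and in $\varphi$. So, uniformly over supercritical eigenfunctions $f$ with $\|f\|_{L_2(\sigma)}=1$, the vectors $u_f=YD[f]$ satisfy
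\begin{equation}\label{e:uf}
u_f=\frac{1-s}\nu Hz_f+o_P(\sqrt n),\qquad\ip{u_f}{z_f}=n(1+o_P(1)).
\end{equation}

Choose $C$ so that, with probability at least $1-\gamma/4$, we have $\|P\|_F\le C$ and $\|z_f\|\le C\sqrt n$ for all these $f$. On this event, up to an exception of probability $o(1)$, \eqref{e:uf} gives $\|u_f\|\ge\sqrt n/(2C)$. Likewise, for fixed $J$, Lemma \ref{l:conc} gives $s_{J+1}(H)\le2C/\sqrt J$.

Let $\Pi$ be the projection on the span of $x_1,\dots,x_{2J}$. For $t=\lceil\log n\rceil$ and large $n$, the prefactor in Theorem \ref{t:hmt} is at most $2$. By Markov's inequality, outside a further event of probability $\gamma/4$,
\[
\|(I-\Pi)H\|\le\frac{16C}{\gamma\sqrt J}.
\]
Fix $J$ so large that the right side is at most $1/(8C^2)$. Since $|\nu|>1$, \eqref{e:uf} then gives $\|(I-\Pi)u_f\|\le\sqrt n/(4C)$, and so $\|\Pi u_f\|\ge\sqrt n/(4C)$. Thus
\[
\max_{i\le2J}\frac1n\bigl|\ip{\sqrt n\,DYx_i}{[f]}\bigr|\ge\frac1{4C\sqrt{2J}}=:2c .
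\]
Clipping changes at most $n/m^2$ entries of $\sqrt n\,DYx_i$. By \eqref{e:UI}, it changes the left side by $o_P(1)$. Every seed $y$ is supported on $U$ and has $\|y\|\le\sqrt n$, so
\[
\ip{h_y}{wf}=\frac1n\ip y{[\bar T(wf)]}=\frac\nu{1-s}\cdot\frac1n\ip y{[f]}+o_P(1).
\]
These errors are again uniform in $f$, by linearity. Hence, with probability at least $1-\gamma/2-o(1)$, the profiles $h_i=h_{y^{s,i}}$ satisfy
\begin{equation}\label{e:corr}
\max_{i\le2J}|\ip{h_i}{wf}|\ge c\qquad\text{for every unit supercritical eigenfunction $f$ of $T_s$.}
\end{equation}

Next we place the profiles in a compact set. For any orthogonal projection $S$ of $L_2(dx)$, Cauchy--Schwarz gives
\[
\E\sup_{\|y\|\le\sqrt n}\|Sh_y\|_2^2\le\E\,\frac1n\sum_u\|S\bar Q(X_u,\cdot)\|_2^2=\|S\bar T\|_{HS}^2 .
\]
Since $\bar T\to T$ in Hilbert--Schmidt norm, there are projections $S_t$, $t\geq 1$, with finite-dimensional kernels, such that $\sup_n\|S_t\bar T\|_{HS}^2\le\gamma\,8^{-t-1}$. By Markov's inequality, with probability at least $1-\gamma/4$ all seed profiles lie in the compact set
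\[
\mathcal K_0=\bigl\{h:\ \|h\|_2^2\le8\|Q\|_2^2/\gamma,\ \ \|S_th\|_2\le2^{-t}\text{ for all }t\ge1\bigr\}.
\]
Let $\mathcal K$ be the closed subset of $\mathcal K_0^{2J}$ defined by \eqref{e:corr}. This proves (i).

For (ii), let $(h_i)\in\mathcal K$ be measurable for an invariant $\F$, and suppose that $\F\not\supset\F_*$. Then some $f_i$ with $i\le r_0$ has a nonzero projection on $L_2(\F)^\perp$. This projection is an eigenfunction of $T$ with eigenvalue $\mu_i$. So $T$ has norm at least $|\mu_{r_0}|$ on $L_2(\F)^\perp$.

The function $d=T1$ is $\F$-measurable, and hence so is $w$. Thus multiplication by $\sqrt w$ preserves $L_2(\F)^\perp$, and so does $\tilde T_s$. By \eqref{e:s}, the norm of $\tilde T_s$ on this subspace exceeds $\sqrt{\mu_1}\ge\sqrt{\nu_1}$. Since $\tilde T_s$ is compact and self-adjoint, $T_s$ has a unit supercritical eigenfunction $f$ with $\sqrt wf\in L_2(\F)^\perp$. Then $wf\in L_2(\F)^\perp$, so $\ip{h_i}{wf}=0$ for every $i$. This contradicts \eqref{e:corr}.\qed

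\end{document}
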